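\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}

\begin{document}

\title[]{Integrating three Laplacian eigenfunctions\\ per point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quadrature rules on a closed surface that are exact for the first $n$ Laplacian eigenfunctions. A node has two coordinates and a weight, so one may hope that about $n/3$ nodes suffice. We prove that they do: on every closed surface, and for every smooth positive density, there are exact rules with positive weights and
$$N\le \bigl(\tfrac13+o(1)\bigr)\,n$$
nodes. For generic densities the constant $1/3$ cannot be lowered. On the round sphere this gives rules of degree $t$ with at most $(1+o(1))\,t^2/3$ nodes, which is the existence part of McLaren's efficiency conjecture of 1963. The classical product rules need $t^2/2$ nodes. We obtain the corresponding bound $(1+o(1))\,t^2/6$ on the triangle, the disc and the square. The proof uses the low rank of pointwise products of eigenfunctions to reduce the problem to a construction on a flat torus.
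\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a closed connected Riemannian surface, $dV$ is its area element and $|E|$ is the area of a set $E$. We fix real orthonormal eigenfunctions $e_0,e_1,\dots$ with $-\Delta_ge_j=\la_j^2e_j$, listed by increasing frequency, and write $B_n$ for the real span of $e_0,\dots,e_n$. Weyl's law reads
\begin{equation}\label{weyl}
n=(1+o(1))\,\frac{|M|}{4\pi}\,\la_n^2 .
\end{equation}
Given a measure $\mu$, a \emph{rule} with nodes $x_1,\dots,x_N$ and weights $w_1,\dots,w_N$ is \emph{exact} on a space $V$ if
$$\sum_{k=1}^N w_kf(x_k)=\int f\,d\mu\qquad\text{for all } f\in V.$$
It is \emph{positive} if every $w_k>0$.\\

How many nodes does a positive rule need in order to be exact on $B_n$? There are $n+1$ equations in $3N$ unknowns, which suggests $N\approx n/3$. The difficulty is that the equations are nonlinear and the solution has to be real, with positive weights.

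The question is classical on $S^2$, where $B_n$ is the space of polynomials of degree at most $t$ when $n+1=(t+1)^2$. McLaren \cite{McL} called $(t+1)^2/(3N)$ the \emph{efficiency} of a rule, and conjectured that the efficiency of the best rules tends to $1$; see also \cite{Atk}. Rules with efficiency close to $1$ have been computed for many individual degrees (Lebedev \& Laikov \cite{LL}, Ahrens \& Beylkin \cite{AB}), and the same is true on the triangle and the square (Xiao \& Gimbutas \cite{XG}).

Much less has been proved for large degree. To our knowledge, the best asymptotic efficiency previously established on the sphere, and for Lebesgue measure on the triangle, the disc and the square, is the value $2/3$ of the Gaussian product rules \cite{Str}. Better rules are known for special weights, such as Chebyshev weights on the square \cite{MP}. On a general surface the best bound we know of is $N\le n+1$, from Tchakaloff's theorem \cite{Tch}. Rules with equal weights and $N\le Cn$, for an unspecified constant $C$, were found by Bondarenko, Radchenko \& Viazovska \cite{BRV} on spheres and by Gariboldi \& Gigante \cite{GG} on manifolds. In the other direction, Steinerberger \cite{St} showed that positive rules for $dV$ need $N\ge(1/4-o(1))\,n$.\\

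We show that efficiency $1$ is attained asymptotically on every surface. Our starting point is the work of Lu, Sogge \& Steinerberger \cite{LSS}. They used Leibniz's rule, Sobolev embedding and Weyl's law to show that the products $e_ie_j$, $i,j\le n$, lie in a space of dimension $O(n^{1+\delta})$, up to errors smaller than any prescribed power of $1/n$. We use a local form of this idea twice. Multiplying by a cutoff barely raises the frequency, so a periodic rule in the plane can be used in each coordinate patch. On the small set left between the patches, all products of two elements of $B_n$ have numerical rank $O(\e n)$, so $O(\e n)$ further nodes integrate all of them. The errors are then small enough to be removed by a fixed point argument.

\section{Main Results}

\begin{theorem}\label{thm1}
Let $d\mu=\rho\,dV$ with $\rho\in C^\infty(M)$ positive, and let $\e>0$. For all sufficiently large $n$ there is a positive rule, exact on $B_n$, with
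\begin{equation}\label{main}
N\le \bigl(\tfrac13+\e\bigr)\,n .
\end{equation}
On the other hand, for a residual set of smooth positive $\rho$, and for all $n$, every rule that is exact on $B_n$ has $N\ge (n+1)/3$.
\end{theorem}

In particular, the round sphere has positive rules of every degree $t$ with at most $(1+o(1))\,t^2/3$ nodes. The bound \eqref{main} is a special case of a result for open subsets, which we apply to plane domains in the last section.

\begin{theorem}\label{thm2}
Let $\Omega\subset M$ be open with $|\partial\Omega|=0$, and let $d\mu=\rho\,dV$ be a finite measure on $\Omega$, with $\rho$ smooth and positive in $\Omega$. Given $A,\e>0$, the following holds for all sufficiently large $n$. If $V\subset B_n$ is a subspace such that
\begin{equation}\label{H}
\|f\|_{L^2(M)}^2\le \la_n^{A}\int_\Omega f^2\,d\mu,\qquad f\in V,
\end{equation}
then there is a positive rule with nodes in $\Omega$, exact on $V$, with
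$$N\le\Bigl(\frac13\,\frac{|\Omega|}{|M|}+\e\Bigr)\,n .$$
\end{theorem}

We write $\la=\la_n$ and $\|f\|=\|f\|_{L^2(M)}$. The exponent $\kappa$ is arbitrarily large. The constants $C,c>0$ may depend on $\kappa$, $\e$ and the other fixed data, but not on $n$ or on elements of $B_n$. The constant $C_M$ depends only on $(M,g)$. Sobolev embedding gives
\begin{equation}\label{sob}
\|f\|_{C^k}\le C\|f\|_{H^{k+2}}\le C\la^{k+2}\|f\|,\qquad f\in B_n .
\end{equation}
In a coordinate patch, $|\xi|$ and $|\xi|_g$ are the Euclidean and Riemannian lengths of a covector, and $\widehat G(\xi)=\int G(x)e^{-ix\cdot\xi}dx$.

The proofs rest on two lemmas. The first is the local version of \cite{LSS} that we need. Part (a) is a standard semiclassical fact (see \cite{Zw}), and sharp global statements about products can be found in \cite{Wy}.

\begin{lemma}\label{products}
Let $\e>0$.

{\rm(a)} Let $U$ be a coordinate patch on which $|\xi|_g\ge|\xi|$, and let $a\in C_0^\infty(U)$. Then, for $n\ge1$ and $f\in B_n$,
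$$|\widehat{af}(\xi)|\le C|\xi|^{-\kappa}\|f\|\qquad\text{if }\ |\xi|\ge(1+\e)\la .$$

{\rm(b)} Let $K\subset M$ be compact with $|K|<\e$. For large $n$ there is a space $W_n$ of bounded real Borel functions on $K$, containing the constants, with $\dim W_n\le C_M\,\e\la^2$ and
$$\inf_{G\in W_n}\ \sup_K|fh-G|\le C\la^{-\kappa}\|f\|\,\|h\|,\qquad f,h\in B_n .$$
\end{lemma}

The second lemma is the source of the constant $1/3$. For a lattice $\Gamma\subset\R^2$, let $\Gamma^*$ be the set of $\xi$ with $\xi\cdot\Gamma\subset2\pi\Z$. Let $\mathcal T$ be the space of trigonometric polynomials on $\T=\R^2/\Gamma$ with frequencies $\xi\in\Gamma^*$, $|\xi|<1$. When $\Gamma^*$ is fine, $\dim\mathcal T$ is close to $|\T|/(4\pi)$.

\begin{lemma}\label{torus}
For every $\e>0$ there are a lattice $\Gamma$ and a positive measure $\nu$ with finite support $Y\subset\T$ such that
\begin{itemize}
\item[(i)] $\int F\,d\nu=\int_\T F\,dx$ for all $F\in\mathcal T$;
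\item[(ii)] if $F\in\mathcal T$ and $F$, $\nabla F$ vanish on $Y$, then $F=0$;
\item[(iii)] $\#Y\le(1+\e)\,|\T|/(12\pi)$;
\item[(iv)] every point of $\R^2$ is within distance $\e$ of $\Gamma^*$.
\end{itemize}
\end{lemma}

We also use Tchakaloff's theorem in the form due to Richter \cite{Ri} (see also \cite{BT}): for a finite measure on a set $X$ and an $m$-dimensional space of real integrable functions on $X$, there is an exact positive rule with at most $m$ nodes in $X$.

\section{Proofs}

\subsection{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}}

\begin{proof}
We begin with Theorem \ref{thm2}. Fix $0<\e<1/2$. It suffices to prove the bound with $C_M\e$ in place of $\e$. Let $\Gamma,\nu,Y$ be as in Lemma \ref{torus}, and put $\Lambda=\la(1+\e)/(1-\e)$.

\smallskip
\emph{Step 1. An almost exact rule.} Every sufficiently small geodesic disc carries coordinates in which
\begin{equation}\label{coord}
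|\xi|\le|\xi|_g\le(1+\e)|\xi| .
\end{equation}
By Vitali's covering theorem and $|\partial\Omega|=0$, there are finitely many disjoint discs $U_\alpha$ of this kind with closures in $\Omega$, and functions $\chi_\alpha\in C_0^\infty(U_\alpha)$ with $0\le\chi_\alpha\le1$, such that the following holds. If $\chi_0=1-\sum_\alpha\chi_\alpha$, then the closure $K$ of $\{x\in\Omega:\chi_0(x)>0\}$ has $|K|<\e$.

In $U_\alpha$ write $d\mu=\rho_\alpha\,dx$. We regard $\nu$ as a periodic measure on $\R^2$ with support $Y+\Gamma$. As nodes in $U_\alpha$ we take the points $z=y/\Lambda$ with $y\in Y+\Gamma$ and $\chi_\alpha(z)>0$, and as weights
$$w_z=\Lambda^{-2}\,\nu(\{y\})\,\chi_\alpha(z)\rho_\alpha(z).$$
Let $Z_*$ be the set of all these nodes, for all $\alpha$. By Poisson summation,
$$\sum_{z\in Z_*\cap U_\alpha}w_zf(z)=\sum_{\xi\in\Gamma^*}c_\xi\;\widehat{\chi_\alpha\rho_\alpha f}(\Lambda\xi),\qquad c_\xi=\frac1{|\T|}\int_\T e^{i\xi\cdot y}\,d\nu(y).$$
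By Lemma \ref{torus}(i), $c_0=1$, $|c_\xi|\le1$, and $c_\xi=0$ for $0<|\xi|<1$. By Lemma \ref{products}(a), the sum therefore equals $\int f\chi_\alpha\,d\mu+O(\la^{-\kappa}\|f\|)$ for $f\in B_n$.

Next we apply Richter's theorem to the measure $\chi_0\,d\mu$ on $\{x\in\Omega:\chi_0>0\}$ and the space $W_n$ of Lemma \ref{products}(b). This gives a positive rule with node set $Z_0\subset\Omega$ and $\#Z_0\le C_M\e\la^2$. Its total weight is $\int\chi_0\,d\mu$, and so
\begin{equation}\label{rest}
\Bigl|\sum_{z\in Z_0}w_zf(z)h(z)-\int fh\,\chi_0\,d\mu\Bigr|\le C\la^{-\kappa}\|f\|\,\|h\|,\qquad f,h\in B_n .
\end{equation}
Let $Z$ be the disjoint union of $Z_*$ and $Z_0$. Taking $h=1$ in \eqref{rest}, we get
\begin{equation}\label{almost}
\Bigl|\sum_{z\in Z}w_zf(z)-\int f\,d\mu\Bigr|\le C\la^{-\kappa}\|f\|,\qquad f\in B_n .
\end{equation}
In particular $\sum_Zw_z\le C$. By \eqref{coord} we have $dx\le(1+\e)^2dV$ in each patch. Hence Lemma \ref{torus}(iii) and \eqref{weyl} give, for large $n$,
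\begin{equation}\label{count}
\#Z\le\frac{(1+\e)^3}{12\pi}\,\bigl(|\Omega|+o(1)\bigr)\Lambda^2+C_M\e\la^2\le\Bigl(\frac13\frac{|\Omega|}{|M|}+C_M\e\Bigr)n .
\end{equation}

\smallskip
\emph{Step 2. A sampling inequality.} With gradients taken in the coordinates of the patches, put
$$[f,h]=\sum_{z\in Z}w_zf(z)h(z)+\sum_{z\in Z_*}w_z\nabla f(z)\cdot\nabla h(z).$$
We claim that, for large $n$,
\begin{equation}\label{coercive}
[f,f]\ge c\la^{-A}\|f\|^2,\qquad f\in V .
\end{equation}

We first work in the plane. Let $m\ge1$ be an integer, and let $F$ be a trigonometric polynomial on $\R^2/m\Gamma$ with frequencies $|\xi|<1-\e$. By Lemma \ref{torus}(iv), the cosets of $\Gamma^*$ in $m^{-1}\Gamma^*$ have representatives $\theta$ with $|\theta|\le\e$. Thus $F=\sum_\theta e^{i\theta\cdot y}F_\theta$ with $F_\theta\in\mathcal T$. Since $\mathcal T$ is a fixed finite-dimensional space, Lemma \ref{torus}(ii) gives
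$$\int_\T|F_\theta|^2\le C\sum_{y\in Y}\bigl(|F_\theta(y)|^2+|\nabla F_\theta(y)+i\theta F_\theta(y)|^2\bigr).$$
We sum over $\theta$, using orthogonality on the left and Plancherel's theorem for the finite group $\Gamma/m\Gamma$ on the right. The result is
\begin{equation}\label{bloch}
\int_{\R^2/m\Gamma}|F|^2\le C\sum_{y\in(Y+\Gamma)/m\Gamma}\bigl(|F(y)|^2+|\nabla F(y)|^2\bigr),
\end{equation}
with $C$ independent of $m$.

Now choose $\psi_\alpha\in C_0^\infty(\{\chi_\alpha>0\})$ equal to $1$ on $\{\chi_\alpha\ge1/2\}$. Choose $m$ with $C_1\le m/\Lambda\le C_1+1$, where the constant $C_1$ is so large that $U_\alpha$ projects injectively to the torus $\R^2/(m/\Lambda)\Gamma$. Expand $\psi_\alpha f$ in a Fourier series on this torus, and let $G$ be the part with frequencies $|\xi|<(1+\e)\la$. The frequencies are uniformly separated, so Lemma \ref{products}(a) gives
$$\|\psi_\alpha f-G\|_{C^1}\le C\la^{-\kappa}\|f\| .$$
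We apply \eqref{bloch} to $F(y)=G(y/\Lambda)$ and then replace $G$ by $\psi_\alpha f$. Since $w_z\ge c\la^{-2}$ at the nodes of $Z_*$ in the support of $\psi_\alpha$, we obtain
$$\int|\psi_\alpha f|^2dx\le C[f,f]+C\la^{-\kappa}\|f\|^2 .$$
Outside the sets $\{\chi_\alpha\ge1/2\}$ we have $\chi_0>1/2$. So \eqref{rest} with $h=f$ gives
$$\int_\Omega f^2d\mu\le C\sum_\alpha\int|\psi_\alpha f|^2dx+2\int f^2\chi_0\,d\mu\le C[f,f]+C\la^{-\kappa}\|f\|^2 .$$
Together with \eqref{H}, and with $\kappa>A$, this proves \eqref{coercive}.

\smallskip
\emph{Step 3. Making the rule exact.} As in \cite{BRV}, we move the nodes along the gradient of a function in the space and use Brouwer's theorem. Let $\beta=A+11$, and let $h\in V$ satisfy $\|h\|\le\la^{-\beta}$. By \eqref{sob}, $\|h\|_{C^1}\le C\la^{3-\beta}$. Define a rule $\sigma_h$ by replacing each weight $w_z$ by $w_z(1+h(z))$ and moving each $z\in Z_*$ to $z+\nabla h(z)$. For large $n$ this rule is positive and its nodes lie in $\Omega$. Write
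$$\int f\,d\sigma_h-\int f\,d\mu=[h,f]+\mathcal E_h(f),\qquad f\in V .$$
The linear functional $\mathcal E_h$ depends continuously on $h$. By Taylor's formula, \eqref{almost} and \eqref{sob},
$$|\mathcal E_h(f)|\le C\la^{-\kappa}\|f\|+C\|h\|_{C^1}^2\|f\|_{C^2}\le C\bigl(\la^{-\kappa}+\la^{10-2\beta}\bigr)\|f\| .$$
By \eqref{coercive} there is a unique $\Phi(h)\in V$ with $[\Phi(h),f]=-\mathcal E_h(f)$ for all $f\in V$. Taking $\kappa=A+\beta+1$, we find
$$\|\Phi(h)\|\le C\la^A\bigl(\la^{-\kappa}+\la^{10-2\beta}\bigr)\le C\la^{-\beta-1}.$$
For large $n$, therefore, $\Phi$ is a continuous map of the ball $\{h\in V:\|h\|\le\la^{-\beta}\}$ into itself. If $h$ is a fixed point, then $\sigma_h$ is exact on $V$. In view of \eqref{count}, this proves Theorem \ref{thm2}.

\smallskip
The bound \eqref{main} is the case $\Omega=M$, $V=B_n$, $A=1$. For the second assertion of Theorem \ref{thm1}, fix integers $n,N,R$ with $3N<n+1$. The functionals on $B_n$ given by $N$ nodes and weights in $[-R,R]$ form the image of a compact set under a smooth map from a manifold of dimension $3N$. They therefore form a closed nowhere dense subset of $B_n^*$. The map sending $\rho$ to the functional $f\mapsto\int f\rho\,dV$ is a continuous linear surjection from $C^\infty(M)$ to $B_n^*$, and hence is open. So the preimage of that subset is closed and nowhere dense. Taking the union over $n,N,R$ finishes the proof.
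\end{proof}

\subsection{Proof of Lemma \ref{products}}

\begin{proof}
(a) Fix $j\le n$ and $|\xi|\ge(1+\e)\la$. For $b\in C_0^\infty(U)$ put $I(b)=\int e_j\,b\,e^{-ix\cdot\xi}\,dV$. The function $P(x)=|\xi|_g^2-\la_j^2$ satisfies $P\ge c|\xi|^2$. Hence $1/P$ and all its $x$-derivatives are $O(|\xi|^{-2})$ on the support of $a$. By Leibniz's rule,
$$(-\Delta_g-\la_j^2)\bigl(P^{-1}b\,e^{-ix\cdot\xi}\bigr)=(b-Tb)\,e^{-ix\cdot\xi},$$
where
$$Tb=\Delta_g(b/P)-2i\langle\xi,d(b/P)\rangle_g-i(b/P)\,\Delta_g(x\cdot\xi).$$
The left side is orthogonal to $e_j$, so $I(b)=I(Tb)$. For $b$ supported in the support of $a$, the same is true of $Tb$, and $\|Tb\|_{C^k}\le C|\xi|^{-1}\|b\|_{C^{k+2}}$. Starting from $b=a/\sqrt{\det g}$ and iterating, we get $|\widehat{ae_j}(\xi)|\le C|\xi|^{-\kappa}$. Summing over $j$ costs a factor $\sqrt{n+1}\le C|\xi|$, which is harmless because $\kappa$ is arbitrary.

(b) Fix a cover of $M$ by finitely many compact sets, each contained in a coordinate patch on which $|\xi|\le|\xi|_g\le2|\xi|$. For small $\delta$, the set $K$ is covered by coordinate squares $S$ of side $\delta$ with total Euclidean area at most $C_M\e$. For each $S$, choose a cutoff $a$ equal to $1$ on $S$ and supported inside the concentric square of side $2\delta$. Expand $af$ in a Fourier series on the larger square. By part (a), on $S$ the function $f$ is uniformly within $C\la^{-\kappa}\|f\|$ of a real trigonometric polynomial with frequencies $|\xi|\le2\la$.

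By \eqref{sob}, it follows that on $S$ the product $fh$ is within $C\la^{2-\kappa}\|f\|\|h\|$ of a real trigonometric polynomial with frequencies $|\xi|\le4\la$. For $\la\ge1/\delta$, these polynomials form a space of dimension at most an absolute constant times $\delta^2\la^2$. Split $K$ into disjoint Borel pieces, one in each square, and let $W_n$ consist of the functions that agree with such a polynomial on each piece.
\end{proof}

\subsection{Proof of Lemma \ref{torus}}

We start from the triangular lattice, whose nodes impose independent conditions. The functions vanishing to second order on it split into three components of equal size. Two components are removed by the values and tangential derivatives at new nodes placed on lines. The normal derivatives at the same nodes remove almost all of the third. Thus nearly all of the three parameters per node are used.

\begin{proof}
\emph{Step 1. Adding nodes.} Let $V$ be a finite-dimensional space of smooth real functions on a torus. For a finite set $X$, put
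$$V[X]=\{f\in V: f=0\text{ and }\nabla f=0\text{ on }X\}.$$
Let $N(V)$ be the least size of the support $X$ of a positive measure that annihilates $V$ and has $V[X]=\{0\}$, with $N(\{0\})=0$. We need two facts.

First, if all elements of $V$ have mean zero, then
\begin{equation}\label{base}
N(V)\le2\dim V .
\end{equation}
Indeed, no nonzero element of $V$ is nonnegative, so the convex cone generated by the point evaluations is all of $V^*$. Choose evaluations $\delta_{x_k}$ forming a basis of $V^*$. By Carath\'eodory's theorem, $-\sum_k\delta_{x_k}$ is a positive combination of at most $\dim V$ evaluations. This gives \eqref{base}.

Second, if a positive measure with finite support $X$ annihilates $V$, then
\begin{equation}\label{add}
N(V)\le\#X+N(V[X]).
\end{equation}
To see this, let $\Phi_1(\mathbf a)\in V^*$ be the functional defined by a list $\mathbf a$ of $\#X$ nodes and weights, and let $\mathbf a_0$ describe the given measure. Define $\Phi_2(\mathbf b)\in V^*$ in the same way, with $\mathbf b_0$ describing a measure that realizes $N(V[X])$. Since the weights are nonzero, the range of $D\Phi_1(\mathbf a_0)$ is the annihilator of $V[X]$. Hence $\Phi_2(\mathbf b_0)=-D\Phi_1(\mathbf a_0)\mathbf r_0$ for some $\mathbf r_0$. Because $\Phi_1(\mathbf a_0)=0$, the map
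$$\Psi(\delta,\mathbf r,\mathbf b)=\delta^{-1}\Phi_1(\mathbf a_0+\delta\mathbf r)+\Phi_2(\mathbf b)$$
extends smoothly to $\delta=0$, and it vanishes at $(0,\mathbf r_0,\mathbf b_0)$. Its derivative in $(\mathbf r,\mathbf b)$ at that point is onto, since no nonzero $f\in V$ vanishes to second order on both sets of nodes. By the implicit function theorem, for small $\delta>0$ there is a nearby zero at which this derivative is still onto. At this zero, $\delta\Psi$ is given by a positive measure that annihilates $V$. Surjectivity says that no nonzero $f\in V$ vanishes to second order on its support. This proves \eqref{add}.

\smallskip
\emph{Step 2. The triangular lattice.} We use coordinates $x=(2u,2v/\sqrt3)$ and $\xi=(p/2,\sqrt3q/2)$, so that $x\cdot\xi=pu+qv$ and $|\xi|<1$ becomes $p^2+3q^2<4$. Let $Q$ be a large even integer, and let $\T$ be the torus on which $u$ and $v$ have period $2\pi Q$. The frequencies are $(p,q)\in Q^{-1}\Z^2$, so (iv) holds for large $Q$. Also
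\begin{equation}\label{target}
\frac{|\T|}{12\pi}=\frac{4\pi}{3\sqrt3}\,Q^2=(2+4\tau)\,Q^2,\qquad\text{where }\ \tau=\frac{\pi}{3\sqrt3}-\frac12 .
\end{equation}
From now on $V$ is the space of real elements of $\mathcal T$ with mean zero. It suffices to prove that
\begin{equation}\label{goal}
N(V)\le(2+4\tau)\,Q^2+O(Q).
\end{equation}
Indeed, the resulting measure, normalized to have mass $|\T|$, satisfies (i) and (iii). By (i), an element of $\mathcal T$ that vanishes on its support has mean zero, and so (ii) holds as well.

Let $X\subset\T$ consist of the $2Q^2$ points $(u,v)=(\pi k,\pi l)$ with $k+l$ even. Its dual lattice is $\mathcal L=\{(p,q)\in\Z^2:p+q\text{ even}\}$, which in the variable $\xi$ is the triangular lattice of side $1$. Since $\mathcal L$ meets the open unit disc only at $0$, counting measure on $X$ annihilates $V$.

Characters from different cosets of $\mathcal L$ are linearly independent on $X$. So $f=\sum c_\xi e^{i\xi\cdot x}$ vanishes to second order on $X$ exactly when
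\begin{equation}\label{affine}
\sum c_\xi=0\quad\text{and}\quad\sum c_\xi\,\xi=0\qquad\text{over each coset of }\mathcal L .
\end{equation}
Consider one coset. The origin lies in one of its closed triangles. The only points of the coset that can be at distance less than $1$ from the origin are the vertices of that triangle and the outer vertices of the three adjacent triangles. The last three points are at distance $2$ from each other, so at most one of them occurs. Thus the frequencies in the coset are vertices of a single rhombus. Then \eqref{affine} has a nonzero solution only if all four vertices occur, and in that case the coefficients are proportional to $1,1$ on one diagonal and $-1,-1$ on the other.

There are three orientations of the rhombus. Accordingly every $f\in V[X]$ has a canonical decomposition, linear in $f$,
\begin{equation}\label{decomp}
f=G_0S_0+G_+S_++G_-S_-,
\end{equation}
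where
\begin{align*}
S_0&=\cos u-\cos v=2\sin\tfrac{u+v}2\,\sin\tfrac{v-u}2,\\
S_\pm&=\cos\tfrac{u\pm v}2-\cos\tfrac{3u\mp v}2=2\sin u\,\sin\tfrac{u\mp v}2 .
\end{align*}
The frequencies of $G_0,G_\pm$ are the centres of the rhombi, and they lie in $Q^{-1}\Z^2$ because $Q$ is even.

Put $\phi(p)=\sqrt{(4-p^2)/3}$. A frequency $(p,q)$ of $G_0$ has $(p,q\pm1)$ in the ellipse $p^2+3q^2<4$, so it lies in
$$\mathcal A=\{(p,q)\in Q^{-1}\Z^2:\ |p|<1,\ |q|<\phi(p)-1\}.$$
A frequency $(p,q)$ of $G_+$ has $(p,q)\pm(\frac32,-\frac12)$ in the ellipse. So $|p|<1/2$, and for given $p$ the number $q$ lies in an open interval of length
$$D(p)=\phi(\tfrac32+p)+\phi(\tfrac32-p)-1 .$$
The function $D$ is even and concave, and $D(1/2)=0$. Direct integration gives
\begin{equation}\label{integrals}
\int_0^1(\phi-1)\,dp=\tau,\qquad\int_0^{1/2}D\,dp=2\tau,\qquad\#\mathcal A=4\tau Q^2+O(Q).
\end{equation}

\smallskip
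\emph{Step 3. Removing $G_+$ and $G_-$.} For $j=0,1,\dots$ let
$$a_j=\#\{k\in\Z:\ 0\le k<Q/2,\ QD(k/Q)>2j\},$$
and let $J$ be the first index with $a_J=0$. Exactly $\lceil QD(k/Q)/2\rceil$ indices $j$ have $a_j>k$. Since $D$ decreases on $[0,1/2]$, it follows that
\begin{equation}\label{rows}
\sum_ja_j=\tau Q^2+O(Q),\qquad\sum_j\min(a_j,m)\ge\frac{Q^2}2\int_0^{m/Q}D\quad(0\le m\le Q/2).
\end{equation}

Split $\Z/Q\Z$ into the pairs $\{2m,2m+1\}$, $0\le m<Q/2$. For $j<J$, let $I_j$ be a union of $a_j$ pairs. Let $v_0,\dots,v_{J-1}$ be real numbers, distinct modulo $2\pi Q$, with $\sin v_j\ne0$. These will be specified in Step 4. Define the rows
$$X_j^+=\{(2\pi\ell-v_j,\,v_j):\ \ell\in I_j\},$$
and let $X_j^-$ be the image of $X_j^+$ under the reflection $v\mapsto-v$.

On the line $u=2\pi\ell-v$ we have $S_0=S_-=0$ and $S_+=2(-1)^\ell\sin^2v$. So for $f\in V[X]$,
\begin{equation}\label{online}
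f(2\pi\ell-v,v)=2(-1)^\ell\sin^2v\sum_{|k|<Q/2}e^{2\pi ik\ell/Q}P_k(v),
\end{equation}
where $P_k$ collects the terms of $G_+$ with $p=k/Q$. Each $P_k$ is a power of $e^{iv/Q}$ times a polynomial in $e^{iv/Q}$ of degree less than $QD(k/Q)$.

We claim that, for $0\le j\le J$, if $f\in V[X]$ vanishes to second order on $X_0^+,\dots,X_{j-1}^+$, then
\begin{equation}\label{recede}
\text{every $P_k$ has a double zero at each of $v_0,\dots,v_{j-1}$.}
\end{equation}
Note that \eqref{recede} and the bound on the degree imply $P_k=0$ for $|k|\ge a_j$. The claim is empty for $j=0$. Suppose that it holds for some $j<J$, and that $f$ also vanishes to second order on $X_j^+$. The sum in \eqref{online} then involves only the $2a_j-1$ consecutive values $|k|<a_j$. At $v=v_j$, this sum and its $v$-derivative vanish for $2a_j$ distinct residues $\ell$. By Vandermonde's determinant, $P_k(v_j)=P_k'(v_j)=0$ for all $k$. This proves the claim. The case $j=J$ shows that $G_+=0$ if $f$ vanishes to second order on all the rows $X_j^+$.

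Moreover, each row carries a positive measure that annihilates every $f\in V[X]$ vanishing to second order on the earlier rows. Following Gale's description of the facets of cyclic polytopes \cite{Ga2}, we take the weights
$$w_j(\ell)=\prod_{m:\ 2m\notin I_j}\sin\frac{\pi(\ell-2m)}Q\,\sin\frac{\pi(\ell-2m-1)}Q .$$
On $\Z/Q\Z$ this function is positive on $I_j$ and zero elsewhere. It is a combination of the characters $e^{2\pi ir\ell/Q}$ with $|r|\le Q/2-a_j$. At $v=v_j$, the right side of \eqref{online} is a combination of those with $|r-Q/2|<a_j$. The two sets of characters are disjoint, so $\sum_\ell w_j(\ell)f(2\pi\ell-v_j,v_j)=0$.

The reflection $v\mapsto-v$ preserves $V[X]$ and exchanges $S_+$ with $S_-$. So the same statements hold for the rows $X_j^-$ and the function $G_-$. Let $V_*$ be the space of $f\in V[X]$ that vanish to second order on all the rows $X_j^\pm$. We apply \eqref{add} to $X$ and then to each row in turn, and finish with \eqref{base}. This gives
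\begin{equation}\label{almostgoal}
N(V)\le2Q^2+4\sum_ja_j+2\dim V_*=(2+4\tau)\,Q^2+2\dim V_*+O(Q).
\end{equation}
Every $f\in V_*$ has the form $G_0S_0$. At the points of the rows, $S_0=0$ and $\nabla S_0\ne0$, because $\sin v_j\ne0$. Hence $G_0$ vanishes on all the rows. By \eqref{integrals} and \eqref{almostgoal}, the bound \eqref{goal} will follow if we can choose the $I_j$ and $v_j$ so that
\begin{equation}\label{rank}
\text{the characters in $\mathcal A$, restricted to $\textstyle\bigcup_j(X_j^+\cup X_j^-)$, have rank $\ge4\tau Q^2-O(Q)$.}
\end{equation}

\smallskip
\emph{Step 4. Choosing the rows.} For $|t|\le1/2$ put
$$H(t)=\phi(\tfrac12+t)+\phi(\tfrac12-t)-2 .$$
This function is even, concave and strictly positive, and $\int_0^{1/2}H=\tau$. The function $D/2-H$ is also concave. Indeed, $-\phi''$ is a positive multiple of the convex function $\omega(p)=(4-p^2)^{-3/2}$, and
\begin{align*}
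\tfrac12\bigl(\omega(\tfrac32+t)+\omega(\tfrac32-t)\bigr)&\ge\omega(\tfrac32)>0.43,\\
\omega(\tfrac12+t)+\omega(\tfrac12-t)&\le\omega(0)+\omega(1)<0.32 .
\end{align*}
Being even, $D/2-H$ decreases on $[0,1/2]$, where its integral is zero by \eqref{integrals}. Therefore
\begin{equation}\label{major}
\int_0^tH\le\frac12\int_0^tD,\qquad0\le t\le\tfrac12 .
\end{equation}
For $0\le m<Q/2$ let $b_m=\lfloor QH((m+1)/Q)\rfloor-2$. For large $Q$ these integers are positive and nonincreasing, with $\sum b_m=\tau Q^2+O(Q)$. By \eqref{major} and \eqref{rows},
$$b_0+\dots+b_{m-1}\le\sum_j\min(a_j,m)\qquad(0\le m\le Q/2).$$
By the Gale--Ryser theorem \cite{Ga1,Ry}, these inequalities imply that there is a $0$--$1$ matrix with column sums $b_m$ and row sums at most $a_j$. (To reduce to the usual statement with equal totals, append columns of sum one.) We choose $I_j$ to contain the pair $\{2m,2m+1\}$ whenever the entry $(j,m)$ is $1$, and add arbitrary pairs until there are $a_j$ of them. The entries equal to $1$ select a subset $Y^+\subset\bigcup X_j^+$ with exactly $b_{\lfloor\ell/2\rfloor}$ points on the line $u=2\pi\ell-v$, for $0\le\ell<Q$.

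Next we select equally many frequencies. For $0\le k<Q$, put $m(k)=k-Q/2$ if $k\ge Q/2$, and $m(k)=Q/2-1-k$ otherwise. The number of $(p,q)\in\mathcal A$ with $q>0$ and $p\in\{k/Q,\,k/Q-1\}$ is at least
$$QH(k/Q-\tfrac12)-2\ge b_{m(k)} .$$
Choose $b_{m(k)}$ of them for each $k$, and call the resulting set $\mathcal A^+$. Then
$$\#\mathcal A^+=\#Y^+=2\sum_mb_m=2\tau Q^2+O(Q).$$
If $G$ has frequencies in $\mathcal A^+$, then
$$G(2\pi\ell-v,v)=\sum_{k=0}^{Q-1}e^{2\pi ik\ell/Q}R_k(v),$$
where $R_k$ is a combination of $b_{m(k)}$ exponentials $e^{i(q-p)v}$. These exponentials are distinct, since $0<q<1$.

We now use two degenerations, in the spirit of the m\'ethode d'Horace \cite{AH} and of Dumnicki's cutting of diagrams \cite{Du}. First take $v_j=j\delta$. We claim that, for small $\delta>0$, the square matrix of the characters in $\mathcal A^+$ at the points of $Y^+$ is invertible. Pass to divided differences on each line and let $\delta\to0$. It is then enough to show that the conditions
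$$\sum_ke^{2\pi ik\ell/Q}R_k^{(r)}(0)=0\qquad(0\le\ell<Q,\ \ 0\le r<b_{\lfloor\ell/2\rfloor})$$
force $G=0$. Suppose by induction that every $R_k$ vanishes to order $r$ at $0$. Then $R_k=0$ whenever $b_{m(k)}\le r$. The remaining $k$ are $2m_r$ consecutive integers, where $m_r=\#\{m:b_m>r\}$, and the condition of order $r$ holds for $2m_r$ distinct residues $\ell$. By Vandermonde's determinant, $R_k^{(r)}(0)=0$ for all $k$. This completes the induction, and $G=0$. We fix such a $\delta<1/J$ and denote the nonzero determinant by $\Delta$.

Finally take $v_j=j\delta+s$. Let $Y^-$ and $\mathcal A^-$ be the reflections of $Y^+$ and $\mathcal A^+$. Consider the square matrix of the characters in $\mathcal A^+\cup\mathcal A^-$ at the points of $Y^+$ and $Y^-$. Its entry for the frequency $(p,q)$ and a point of $Y^\pm$ is $e^{-isp}e^{\pm isq}$ times its value at $s=0$. Remove the factors $e^{-isp}$, and expand the determinant by Laplace's rule along $Y^+$. We get a linear combination of the exponentials
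$$\exp\Bigl(is\Bigl(\sum_{(p,q)\in\mathcal C}q-\sum_{(p,q)\notin\mathcal C}q\Bigr)\Bigr),\qquad\mathcal C\subset\mathcal A^+\cup\mathcal A^-,\quad\#\mathcal C=\#\mathcal A^+ .$$
Since $q>0$ on $\mathcal A^+$ and $q<0$ on $\mathcal A^-$, the largest frequency occurs only for $\mathcal C=\mathcal A^+$. Its coefficient is $\pm\Delta^2\ne0$. Hence the determinant vanishes only for a discrete set of $s$. We choose $s$ outside this set and such that all $\sin v_j\ne0$. The rank in \eqref{rank} is then at least $2\#\mathcal A^+=4\tau Q^2+O(Q)$, and the proof is complete.
\end{proof}

\subsection{Some Remarks}
The lower bound in Theorem \ref{thm1} concerns generic densities. We do not prove that $1/3$ is optimal for the area measure of the round sphere. There, Theorem \ref{thm1} and \cite{St} confine the smallest number of nodes of a positive rule to the range between $(1/4-o(1))\,t^2$ and $(1/3+o(1))\,t^2$. So efficiency $1$ is achievable in the limit, while the possibility of exceeding it remains open.

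The weights produced by \eqref{add} have very different sizes. The proof therefore says nothing new about designs, where all weights are equal, and it is not meant as a practical construction.

The reduction to the torus works in any dimension $d$. The proof of Lemma \ref{torus}, however, uses the geometry of the triangular lattice, and we do not know whether $(1+o(1))\,n/(d+1)$ nodes suffice when $d\ge3$.

\section{Quadrature with rapidly decaying error}

In computations, an error that is smaller than every power of $1/n$ is often as good as no error. Such rules are not limited by the count of parameters, even for the generic densities of Theorem \ref{thm1}.

\begin{theorem}\label{thm5}
Let $\mu$ be as in Theorem \ref{thm1}, and let $\e>0$. For large $n$ there are positive rules with
$$N\le\Bigl(\frac{\sqrt3}{2\pi}+\e\Bigr)n,\qquad\frac{\sqrt3}{2\pi}=0.2756\ldots,$$
such that, for every $\kappa$,
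$$\Bigl|\sum_kw_kf(x_k)-\int f\,d\mu\Bigr|\le C_\kappa\,n^{-\kappa}\|f\|,\qquad f\in B_n .$$
\end{theorem}

\begin{proof}
The proof of \eqref{almost} used only property (i) of Lemma \ref{torus}. That property already holds for equal weights on the triangular lattice $X$. By \eqref{target}, $X$ has $2Q^2/|\T|=\sqrt3/(8\pi^2)$ points per unit area. Using this density in \eqref{count} in place of $1/(12\pi)$ gives the result.
\end{proof}

\section{Results for the triangle, the disc and the square}

We end with the classical problem of integrating polynomials over plane domains. The polynomials of degree at most $t$ in two variables form a space of dimension $(t+1)(t+2)/2$. Efficiency $1$ thus corresponds to about $t^2/6$ nodes, while product rules use about $t^2/4$.

\begin{theorem}\label{thm6}
Let $\mathcal D$ be a triangle, a disc or a square, with Lebesgue measure, and let $\e>0$. For all sufficiently large $t$ there is a positive rule with nodes in the interior of $\mathcal D$, exact for polynomials of degree at most $t$, with
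$$N\le\bigl(\tfrac16+\e\bigr)\,t^2 .$$
\end{theorem}

\begin{proof}
For the unit disc, let $\Omega$ be the open upper hemisphere of $S^2$, let $\rho=x_3$, and let $V$ consist of the functions $P(x_1,x_2)$ with $\deg P\le t$. Here $n+1=(t+1)^2$ and $|\Omega|/|M|=1/2$. For the standard triangle, let $\Omega$ be the open positive octant, let $\rho=4x_1x_2x_3$, and let $V$ consist of the functions $P(x_1^2,x_2^2)$. Here $n+1=(2t+1)^2$ and $|\Omega|/|M|=1/8$. In both cases $\rho\,dV$ is carried to Lebesgue measure on $\mathcal D$, and Theorem \ref{thm2} gives the stated bound once \eqref{H} is checked.

By symmetry, $\|f\|^2\le8\int_\Omega f^2dV$ for $f\in V$. By \eqref{sob}, the points within distance $\la^{-5}$ of $\partial\Omega$ contribute at most $C\la^{-1}\|f\|^2$ to this integral. At the other points of $\Omega$ we have $\rho\ge c\la^{-15}$. Thus \eqref{H} holds with $A=16$ for large $t$.

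For the square $[-1,1]^2$, take $M=(\R/2\pi\Z)^2$, $\Omega=(0,\pi)^2$ and $\rho=\sin x_1\sin x_2$. Let $V$ consist of the functions $P(\cos x_1,\cos x_2)$. Then $V\subset B_n$ with $\la_n=t$, and \eqref{H} follows as above. The frequencies $k$ of $V$ satisfy $|k|_1=|k_1|+|k_2|\le t$. We repeat the proof of Theorem \ref{thm2} in the flat coordinates, measuring frequencies in the norm $|\cdot|_1$. The set $Z_0$ and \eqref{rest} are unchanged, and \eqref{almost} is needed only for $f\in V$ and for constants. Only Lemma \ref{products}(a) and Lemma \ref{torus} have to be replaced.

The first holds for these functions in the norm $|\cdot|_1$, because $\widehat{af}(\xi)=\sum_kc_k\,\widehat a(\xi-k)$ and $|\xi-k|_1\ge c|\xi|_1$ when $|\xi|_1\ge(1+\e)t$.

For the second, put $p=\xi_1+\xi_2$ and $q=\xi_1-\xi_2$, so that $|\xi|_1<1$ means $|p|,|q|<1$. Let $\Gamma_0$ be the lattice whose dual is
$$\Gamma_0^*=\{(p,q)=(2k/3,\,l):\ k,l\in\Z,\ k+l\text{ even}\}.$$
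This dual lattice meets the open square $|p|,|q|<1$ only at $0$. In any of its cosets, the points of the square take at most three values of $p$ and at most two values of $q$, and consecutive values of $p$ have different values of $q$. So there are at most three such points, and they are affinely independent.

Take $\Gamma=Q\Gamma_0$ with $Q$ large, and put equal weights on $Y=\Gamma_0/\Gamma$. Then (i) and (iv) of Lemma \ref{torus} hold for the norm $|\cdot|_1$, and (ii) follows as in \eqref{affine}. The covolume of $\Gamma_0^*$ in the variable $\xi$ is $2/3$, so $Y$ has $1/(6\pi^2)$ points per unit area. Since $|\Omega|=\pi^2$, the count \eqref{count} becomes $\#Z\le(1/6+C_M\e)\,t^2$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB}
{\sc Ahrens, C., and Beylkin, G.}
Rotationally invariant quadratures for the sphere.
{\em Proc. R. Soc. A 465} (2009), 3103--3125.

\bibitem{AH}
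{\sc Alexander, J., and Hirschowitz, A.}
Polynomial interpolation in several variables.
{\em J. Algebraic Geom. 4} (1995), 201--222.

\bibitem{Atk}
{\sc Atkinson, K.}
Numerical integration on the sphere.
{\em J. Austral. Math. Soc. Ser. B 23} (1982), 332--347.

\bibitem{BT}
{\sc Bayer, C., and Teichmann, J.}
The proof of Tchakaloff's theorem.
{\em Proc. Amer. Math. Soc. 134} (2006), 3035--3040.

\bibitem{BRV}
{\sc Bondarenko, A., Radchenko, D., and Viazovska, M.}
Optimal asymptotic bounds for spherical designs.
{\em Ann. Math. 178} (2013), 443--452.

\bibitem{Du}
{\sc Dumnicki, M.}
Cutting diagram method for systems of plane curves with base points.
{\em Ann. Polon. Math. 90} (2007), 131--143.

\bibitem{Ga1}
{\sc Gale, D.}
A theorem on flows in networks.
{\em Pacific J. Math. 7} (1957), 1073--1082.

\bibitem{Ga2}
{\sc Gale, D.}
Neighborly and cyclic polytopes.
{\em Proc. Sympos. Pure Math. 7} (1963), 225--232.

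\bibitem{GG}
{\sc Gariboldi, B., and Gigante, G.}
Optimal asymptotic bounds for designs on manifolds.
{\em Anal. PDE 14} (2021), 1701--1724.

\bibitem{LL}
{\sc Lebedev, V.~I., and Laikov, D.~N.}
A quadrature formula for the sphere of the 131st algebraic order of accuracy.
{\em Dokl. Math. 59} (1999), 477--481.

\bibitem{LSS}
{\sc Lu, J., Sogge, C.~D., and Steinerberger, S.}
Approximating pointwise products of Laplacian eigenfunctions.
{\em J. Funct. Anal. 277} (2019), 3271--3282.

\bibitem{McL}
{\sc McLaren, A.~D.}
Optimal numerical integration on a sphere.
{\em Math. Comp. 17} (1963), 361--383.

\bibitem{MP}
{\sc Morrow, C.~R., and Patterson, T.~N.~L.}
Construction of algebraic cubature rules using polynomial ideal theory.
{\em SIAM J. Numer. Anal. 15} (1978), 953--976.

\bibitem{Ri}
{\sc Richter, H.}
Parameterfreie Absch\"atzung und Realisierung von Erwartungswerten.
{\em Bl. Deutsch. Ges. Versicherungsmath. 3} (1957), 147--162.

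\bibitem{Ry}
{\sc Ryser, H.~J.}
Combinatorial properties of matrices of zeros and ones.
{\em Canad. J. Math. 9} (1957), 371--377.

\bibitem{St}
{\sc Steinerberger, S.}
Spectral limitations of quadrature rules and generalized spherical designs.
{\em IMRN} (2021), 12265--12280.

\bibitem{Str}
{\sc Stroud, A.~H.}
{\em Approximate calculation of multiple integrals}.
Prentice-Hall, Englewood Cliffs, NJ, 1971.

\bibitem{Tch}
{\sc Tchakaloff, V.}
Formules de cubatures m\'ecaniques \`a coefficients non n\'egatifs.
{\em Bull. Sci. Math. 81} (1957), 123--134.

\bibitem{Wy}
{\sc Wyman, E.~L.}
Triangles and triple products of Laplace eigenfunctions.
{\em J. Funct. Anal. 282} (2022), 109404.

\bibitem{XG}
{\sc Xiao, H., and Gimbutas, Z.}
A numerical algorithm for the construction of efficient quadrature rules in two and higher dimensions.
{\em Comput. Math. Appl. 59} (2010), 663--676.

\bibitem{Zw}
{\sc Zworski, M.}
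{\em Semiclassical analysis}, vol.~138 of {\em Graduate Studies in Mathematics}.
Amer. Math. Soc., Providence, RI, 2012.

\end{thebibliography}

\end{document}
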